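\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\sgn}{\mathrm{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Dyson's threefold way in 2D random Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Wigner--Dyson level spacing statistics for the random Schr\"odinger operator of Kotowski and Vir\'ag on the hexagonal lattice, with disorder of fixed strength. All three of Dyson's classes occur for this one real operator, and the shape of the domain selects the class. On a domain of side $n$, the logarithmic spacings near the $k$th smallest positive eigenvalue converge to the bulk spacings of the GOE for a triangle, of the GUE for a rhombus, and of the GSE for half a rhombus. This holds at every index $k\to\infty$ with $k\le n^{1/4-\varepsilon}$. The main step is bulk universality for the full-space and half-space Whittaker measures. We derive it from monotonicity properties of Whittaker functions, without formulas for their correlation functions.
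\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the level spacings of a 2D random Schr\"odinger operator that is tied to the log-Gamma directed polymer. The spacings of a disordered system are expected to be Poissonian in the localized regime, where this is a theorem \cite{Minami}, and to follow random matrix theory otherwise. Random matrix spacings have been obtained on long boxes with noise tending to zero \cite{VV,SV}, and recently for finite-volume Anderson models at weak disorder \cite{weak}. We know of no example on a finite-dimensional lattice with disorder of order one.

Kotowski and Vir\'ag \cite{KV} found an operator with disorder of order one that has random matrix \emph{edge} behavior: the logarithm of its smallest positive eigenvalue has Tracy--Widom fluctuations. Barraquand, Corwin and Dimitrov \cite{BCDi} found the sharp range of parameters for this. For any fixed number of eigenvalues, the Airy point process follows by combining \cite{KV} with the work of Aggarwal and Huang \cite{AH}. We show that the same operator has random matrix \emph{bulk} statistics (Theorem \ref{th:main}). In Dyson's classification a real symmetric operator belongs to the orthogonal class. Here the class depends on the shape of the domain instead, and all three classes appear.

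Let $Q=\{1,\dots,n\}^2$. The \emph{level} of a site $x\in Q$ is $|x|=x_1+x_2-1$. A set $\Omega\subseteq Q$ describes a piece of the hexagonal lattice. Each $x\in\Omega$ gives two vertices $x^\bullet,x^\circ$ joined by a blue edge, and a red edge joins $x^\bullet$ to $(x+e_i)^\circ$ whenever $x+e_i\in\Omega$, $i=1,2$. We use the weights of the mixed model of \cite{KV}. Red edges have weight $1$, and the blue edges have independent weights $\xi_x$ with the Gamma distribution $\Gamma(\gamma,1)$. The operator is the weighted adjacency matrix of this graph. Its positive eigenvalues are $E_1\le E_2\le\cdots$.

We consider three domains:
\begin{enumerate}
\item {\bf (triangle)} $\Omega_1=\{x\in Q:|x|\le n\}$;
\item {\bf (rhombus)} $\Omega_2=Q$, the domain of \cite{KV};
\item {\bf (half rhombus)} $\Omega_4=\{x\in Q:x_1<x_2\}$.
\end{enumerate}
Thus $\Omega_1$ and $\Omega_4$ come from cutting the rhombus along its short and its long diagonal.

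For $\beta\in\{1,2,4\}$ let $\zeta^\beta=(\zeta^\beta_j)_{j\in\Z}$ be the stationary sequence of consecutive gaps of the $\mathrm{Sine}_\beta$ process, with mean $1$. It is the limit of the gaps of Dyson's circular $\beta$-ensemble of $n$ points on a circle of length $n$. It also describes the bulk spacings of the GOE, GUE and GSE \cite{Forrester}. Convergence of sequences will mean convergence of finite-dimensional distributions. Let $\gamma^*=1.4616\ldots$ be the positive zero of $\Gamma'$. Constants $c,C>0$, and those implicit in $\asymp$, depend only on $\gamma$.

\begin{theorem}\label{th:main}
Fix $\gamma<\gamma^*$ and $\beta\in\{1,2,4\}$, and consider the operator on $\Omega_\beta$. Let $k=k(n)\to\infty$ with $k^4\log^3n=o(n)$. There are deterministic numbers $m\asymp(n/k)^{1/3}$ such that
\[
\left(\frac{\log E_{k+j+1}-\log E_{k+j}}{m}\right)_{j\in\Z}\ \Longrightarrow\ \zeta^\beta .
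\]
\end{theorem}

No averaging over the index is involved. These eigenvalues are exponentially small in $n$, and consecutive ones differ by large factors. As in \cite{KV}, the logarithmic scale is therefore the natural one.

Behind Theorem \ref{th:main} is a statement about polymers. Give an up-right path in $Q$ the weight $\prod\xi_x^{-1}$, the product being over its sites. Let $\tau_k$ be the total weight of $k$-tuples of disjoint paths from
\[
S_k=\{(1,1),\dots,(1,k)\}\quad\text{to}\quad T_k=\{(n,n-k+1),\dots,(n,n)\},
\]
with $\tau_0=1$. Put
\[
\lambda_k=\log(\tau_k/\tau_{k-1}),\qquad g_k=\lambda_k-\lambda_{k+1},\qquad m_k=\E g_k .
\]
In the \emph{square polymer} the $\xi_x$ are as above. In the \emph{symmetric polymer} $\xi_{(a,b)}=\xi_{(b,a)}$, and the weights are otherwise independent. They have law $\Gamma(\gamma,1)$ off the diagonal, and on the diagonal they are twice a $\Gamma(\gamma/2,1)$ variable. The two laws of $\lambda=(\lambda_1,\dots,\lambda_n)$ are the full-space and half-space Whittaker measures \cite{COSZ,OSZ}.

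\begin{theorem}\label{th:whittaker}
Let $k\to\infty$, and consider either
\begin{enumerate}[(a)]
\item the square polymer, with $\gamma>0$, $k\log^3n=o(n)$ and $\beta=2$; or
\item the symmetric polymer, with $\gamma<\gamma^*$, $k^4\log^3n=o(n)$ and $\beta=1$.
\end{enumerate}
Then $m_k\asymp(n/k)^{1/3}$ and $(g_{k+j}/m_k)_{j\in\Z}\Rightarrow\zeta^\beta$.
\end{theorem}

At zero temperature the analogous measures are classical matrix ensembles, and the role of reflection symmetries is well known \cite{BR,FR}. At positive temperature no determinantal or Pfaffian formula for the correlations of $\lambda$ is known. Earlier work on coordinates of large index, such as \cite{JO} and \cite{DS} for the KPZ line ensemble, concerns their location.

To pass from polymers to spacings we must locate individual eigenvalues of growing index. In \cite{KV}, products of a fixed number of eigenvalues are compared with $\tau_k$, with error $o(n^{1/3})$ in the logarithm. We prove the following.

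\begin{theorem}\label{th:compare}
Let $\gamma<\gamma^*$ and consider the operator on the rhombus. With probability tending to one, $|\log E_k+\lambda_k|\le Ck\log n$ for all $k\le n/2$.
\end{theorem}

The condition on $k$ in Theorem \ref{th:main} says that this error is smaller than the spacing. We do not reach larger $k$, and we determine $m$ only up to constants. The conjecture of \cite{KV} on the model in which all edge weights are i.i.d.\ also remains open. We expect the following.

\begin{conjecture}
Theorem \ref{th:main} is valid whenever $k\to\infty$ and $k=o(n)$.
\end{conjecture}

The proofs are arranged as follows. Section \ref{sec:eigen} relates the eigenvalues in the three domains to $\lambda$, using a rerouting lemma for disjoint paths. In Section \ref{sec:prob} we write the density of the gaps as $\psi^\beta$, for one function $\psi$ built from a Whittaker function. The key fact is that the force $\nabla\log\psi$ pushes each gap open at most as strongly as a logarithmic gas would, up to a vanishing error. Both forces turn out to have mean zero, so they agree in the limit. A coupling with Dyson's circular Brownian motion then identifies the limit. This last step follows the method used by Liggett \cite{Liggett} for the exclusion process and by Funaki and Spohn \cite{FS} for interfaces. Monotonicity in the gaps was used for non-intersecting Brownian bridges in \cite{AH}. The rerouting lemma and the monotonicity lemma are proved in Section \ref{sec:appendix}.

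\section{Eigenvalues and path systems}\label{sec:eigen}

In this section the weights $\xi_x$ are arbitrary positive numbers and the constants are absolute. Errors are measured by
\[
\Theta=\Theta(\xi)=n\cdot\max\Big\{1,\ \max_x\xi_x^{-1},\ \max_I\prod_{x\in I}\xi_x\Big\},
\]
where $I$ ranges over the horizontal and vertical segments in $Q$.

We start from the reduction in \cite{KV}. The graph is bipartite, so the $E_k$ are the singular values of the block joining the two classes of vertices. After a change of sign on odd levels, this block is
\[
(Af)(x)=\xi_xf(x)-f(x+e_1)-f(x+e_2),\qquad f=0\text{ outside }\Omega_\beta .
\]
Let $G_\beta=A^{-1}$ and $G=G_2$. The entry $G_\beta(x,y)$ is the total weight of the paths from $x$ to $y$ in $\Omega_\beta$. With singular values in decreasing order,
\[
E_k=1/\sigma_k(G_\beta).
\]

A \emph{system} from $S$ to $T$ is a family of disjoint paths in $Q$ with set of sources $S$ and set of sinks $T$. Let $Z(S,T)$ be the total weight of these systems, and let $G(S,T)$ be the corresponding submatrix. The Lindstr\"om--Gessel--Viennot formula gives $|\det G(S,T)|\le Z(S,T)$. Equality holds when planarity forces the pairing of sources with sinks. This is so if $S$ lies on the left side or on one level, and $T$ lies on the right side or on one level.

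Let $L_j$ be the set of sites of level $j$, and put
\[
\tau_k^*=\max_{T\subseteq L_n,\ |T|=k}Z(S_k,T).
\]
We write $S+x$ for $S\cup\{x\}$ when $x\notin S$. The next lemma is proved in Section \ref{sec:appendix}.

\begin{lemma}\label{lm:reroute}
Let $1\le k\le n/2$. For $x,y\in Q$,
\[
Z(S_{k-1}+x,\,T_{k-1}+y)\le\Theta^{4k}\big(\tau_k+\mathbf 1_{x\ne y}\,\tau_{k-1}\big).
\]
For $x,y\in\Omega_1$ and $T\subseteq L_n$ with $|T|=k-1$,
\[
Z(S_{k-1}+x,\,T+y)\le\Theta^{4k}\big(\tau^*_k+\mathbf 1_{x\ne y}\,\tau^*_{k-1}\big).
\]
\end{lemma}

\begin{proposition}\label{prop:sing}
Let $k\le n/2$, and let $M_k$ be the $k\times k$ matrix $G(L_k,L_{2n-k})$. Then
\begin{gather}
k^{-1}e^{\lambda_k}\le\sigma_k(M_k)\le\sigma_k(G)\le\Theta^{Ck}e^{\lambda_k},\label{eq:rhombus}\\
k^{-1}\tau_k^*/\tau^*_{k-1}\le\sigma_k(G_1)\le\Theta^{Ck}\,\tau_k^*/\tau^*_{k-1}.\label{eq:triangle}
\end{gather}
\end{proposition}

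\begin{proof}
A system from $S_k$ to $T_k$ covers all levels $\le k$ and all levels $\ge2n-k$. Hence $\tau_k=\omega|\det M_k|$, where $\omega$ is the product of $\xi_x^{-1}$ over the levels $<k$ and $>2n-k$. A system from $L_k\setminus\{s\}$ to $L_{2n-k}\setminus\{t\}$ extends to a system from $S_{k-1}$ to $T_{k-1}$ by covering exactly these levels. So every cofactor of $M_k$ has modulus at most $\tau_{k-1}/\omega$. The entries of $M_k^{-1}$ are therefore at most $e^{-\lambda_k}$ in modulus. This proves the first inequality in \eqref{eq:rhombus}. The second holds for any submatrix.

For the third, consider the Schur complement
\[
R=G-G(\cdot,T_{k-1})\,G(S_{k-1},T_{k-1})^{-1}\,G(S_{k-1},\cdot).
\]
Since $G-R$ has rank $k-1$, we have $\sigma_k(G)\le n^2\max|R(x,y)|$. The entry $R(x,y)$ vanishes if $x\in S_{k-1}$ or $y\in T_{k-1}$. Otherwise Lemma \ref{lm:reroute} gives
\[
|R(x,y)|=\frac{|\det G(S_{k-1}+x,T_{k-1}+y)|}{\tau_{k-1}}\le\Theta^{4k}(e^{\lambda_k}+1).
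\]
Every system of $k-1$ paths leaves some site vacant, so the same lemma gives
\[
\tau_{k-1}\le\sum_x\xi_x\,Z(S_{k-1}+x,T_{k-1}+x)\le\Theta^{4k+3}\tau_k .
\]
Thus $1\le\Theta^{Ck}e^{\lambda_k}$, and \eqref{eq:rhombus} follows.

The matrix $G_1$ is the restriction of $G$ to $\Omega_1$. Let $T_k^*$ attain the maximum in $\tau_k^*$. Repeating the argument with $G(L_k,T_k^*)$ in place of $M_k$ and $T^*_{k-1}$ in place of $T_{k-1}$ proves \eqref{eq:triangle}. Here $\omega$ involves only the levels $<k$.
\end{proof}

We express the other two domains through polymers on $Q$ by reflection. Let $\xi'$ agree with $\xi$ on the levels $<n$ and be invariant under reflection in $L_n$. Its values on $L_n$ are arbitrary. Splitting systems at $L_n$ gives
\begin{equation}\label{eq:split}
\tau_k(\xi)=\sum_{T\subseteq L_n}Z(S_k,T)Z(T,T_k)\prod_{z\in T}\xi_z,\qquad
\tau_k(\xi')=\sum_{T\subseteq L_n}Z(S_k,T)^2\prod_{z\in T}\frac{\xi_z^2}{\xi_z'},
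\end{equation}
where $Z$ refers to $\xi$. Each sum has at most $n^k$ terms. With $\Theta'=\Theta(\xi)\Theta(\xi')$, the second identity and \eqref{eq:triangle} yield
\begin{equation}\label{eq:triangle2}
|\log\tau_k(\xi')-2\log\tau_k^*|\le Ck\log\Theta',\qquad
|\lambda_k(\xi')-2\log\sigma_k(G_1)|\le Ck\log\Theta' .
\end{equation}

Next let $\xi''$ be symmetric under $(a,b)\mapsto(b,a)$ and agree with $\xi$ on $\Omega_4$. Put $\Theta''=\Theta(\xi)\Theta(\xi'')$.

\begin{proposition}\label{prop:half}
There is a constant $C$ such that the following hold for $k\le n/4$.
\begin{enumerate}[(a)]
\item If $g_{2k-1}(\xi'')>Ck\log\Theta''$, then $|\log\sigma_k(G_4)-\lambda_{2k}(\xi'')|\le Ck\log\Theta''$.
\item $\sum_{i\le k}\lambda_{2i}(\xi'')\le\log\tau_k(\xi)+Ck^2\log\Theta''$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G''$, $M_j''$ and $\lambda''$ refer to $\xi''$. The matrix $G''$ splits into its actions on functions that are even and odd under the symmetry. Call the even part $G_+$. Odd functions vanish on the diagonal, so the odd part is unitarily equivalent to $G_4$. The matrix $M''_j$ splits in the same way, into blocks of sizes $\lceil j/2\rceil$ and $\lfloor j/2\rfloor$. By \eqref{eq:rhombus},
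\[
\sigma_k(G_+)\ge e^{\lambda''_{2k-1}}/(2k),\qquad\sigma_k(G_4)\ge e^{\lambda''_{2k}}/(2k).
\]
On the other hand,
\[
\min\{\sigma_k(G_+),\sigma_k(G_4)\}\le\sigma_{2k}(G'')\le(\Theta'')^{Ck}e^{\lambda''_{2k}}.
\]
Under the hypothesis of (a), with a larger constant, the minimum cannot be $\sigma_k(G_+)$. This proves (a).

For $i\le k$, split paths at $L_{2k}$ and $L_{2n-2k}$. This gives $M''_{2i}=BM''_{2k}B'$, where $B$ and $B'$ commute with the symmetry and have norm at most $(\Theta'')^{Ck}$. So the $i$th singular value of the odd block of $M''_{2k}$ is at least $(\Theta'')^{-Ck}e^{\lambda''_{2i}}$. This block is $G_4(S,T)$, with $S=L_{2k}\cap\Omega_4$ and $T=L_{2n-2k}\cap\Omega_4$. A system in $\Omega_4$ is also a system in $Q$, so
\[
|\det G_4(S,T)|\le Z(S,T)=|\det G(S,T)|\le\prod_{i\le k}\sigma_i(G)\le\Theta^{Ck^2}\tau_k(\xi).
\]
Comparing the two bounds proves (b).
\end{proof}

\section{Probabilistic analysis}\label{sec:prob}

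From now on the weights are random. On the axis of reflection, we let $\xi'$ and $\xi''$ be twice independent $\Gamma(\gamma/2,1)$ variables. Then $\xi''$ is the symmetric polymer.

If $\gamma<\gamma^*$, then $\E\log\xi_x<0$, so $\E\xi_x^s\le1$ for some $s\in(0,\gamma/2)$. In each of $\xi,\xi',\xi''$ the weights on a segment are independent, and at most one lies on the axis. Bounding the maximum by a sum gives $\E\Theta^s\le n^C$. Hence, in all three cases,
\begin{equation}\label{eq:Theta}
\E\log\Theta\le C\log n,\qquad\Pp(\Theta>n^C)\to0 .
\end{equation}
Theorem \ref{th:compare} follows from \eqref{eq:rhombus} and \eqref{eq:Theta}.

\subsection{The Whittaker measures}\label{sec:whittaker}

Until the proof of Theorem \ref{th:main}, $\beta=2$ refers to the square polymer and $\beta=1$ to the symmetric polymer. We use the following known results.

\medskip\noindent
{\bf (F1) Geometric RSK} \cite{COSZ,OSZ}. The weights determine a real array $(t_x)_{x\in Q}$, which is symmetric if the weights are. It satisfies
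\[
t_{(n+1-j,n+1-j)}=\lambda_j,\qquad e^{-\lambda_n}+\sum_{x\to y}e^{t_x-t_y}=\sum_x\xi_x .
\]
The first sum is over the edges $y=x+e_i$ of $Q$, and we call its summands \emph{edge terms}. The density of the array (of its entries with $x_1\le x_2$, if $\beta=1$) is proportional to
\[
\exp\Big\{-\frac\beta2\Big(\gamma\sum_j\lambda_j+e^{-\lambda_n}+\sum_{x\to y}e^{t_x-t_y}\Big)\Big\}.
\]
For $j<n$, let $J_j,J_j'$ be the terms of the two edges entering $(n+1-j,n+1-j)$. Let $\lambda^-$ be the vector $\lambda$ computed from the weights in $\{1,\dots,n-1\}^2$. The last local moves in the construction of the array give, for $j\le n-2$,
\begin{equation}\label{eq:move}
\lambda_j^--\lambda_j=\log(J_{j+1}+J_{j+1}')-\log(1/J_j+1/J_j').
\end{equation}

\medskip\noindent
{\bf (F2) The other reflection} \cite{BOZ}. The vectors $\lambda(\xi')$ and $\lambda(\xi'')$ have the same law.

\medskip\noindent
{\bf (F3) Whittaker functions} \cite{OC,BO}. Let $W$ be the sum of the edge terms in $\{x_1\le x_2\}$. Let $\Psi(\lambda)$ be the integral of $e^{-W}$ over the entries with $x_1<x_2$. We use the same letter for every number of variables. The function $\Psi$ is smooth and depends only on the gaps. It satisfies
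\begin{equation}\label{eq:toda}
\Delta\Psi=2\sum_je^{-g_j}\,\Psi,\qquad
\lim_{s\to\infty}s^{-\binom n2}\Psi(sz)=c_n\prod_{i<l}(z_i-z_l)\quad(z_1>\dots>z_n),
\end{equation}
with $c_n>0$. Let $\lambda(s)$ be a standard Brownian motion started at $\lambda$, with drift $\nu_1>\dots>\nu_n$, and put
\begin{equation}\label{eq:FK}
\Phi_\nu(\lambda)=\E\exp\Big(-\int_0^\infty\sum_je^{-g_j(s)}ds\Big).
\end{equation}
Then $c(\nu)\Phi_\nu\to\Psi$ pointwise as $\nu\to0$, for suitable constants $c(\nu)$.

\medskip\noindent
{\bf (F4) Tightness at the edge.} Let $\bar f=-2\Gamma'(\gamma/2)/\Gamma(\gamma/2)$. For $\beta=2$, the variables $n^{-1/3}(\lambda_i-\bar fn)$, $i=1,2$, are tight \cite{DW}. (This is stated there for even $n$; Lemma \ref{lm:shift}(b) below covers odd $n$.) For $\beta=1$, the variables $n^{-1/3}(\lambda_1-\bar fn)$ are tight \cite{BCDa}.

\medskip
Integrating out the off-diagonal entries and then $\lambda_n$, we find that $(g_1,\dots,g_{n-1})$ has density proportional to $\psi^\beta$, where
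\[
\psi=\Psi\exp\Big(-\frac\gamma2\sum_jjg_j\Big)=\Psi\exp\Big(\frac\gamma2\Big(n\lambda_n-\sum_i\lambda_i\Big)\Big).
\]
By Pr\'ekopa's theorem, $\Psi$, $\psi$ and the density of $\lambda_1$ are log-concave. A tight family of log-concave variables has bounded means, so (F4) gives
\begin{equation}\label{eq:edge}
\E\lambda_1=\bar fn+O(n^{1/3})\qquad(\beta=1,2).
\end{equation}

Derivatives are taken in the variables $\lambda_i$. Put
\[
D_j=\partial_j-\partial_{j+1},\qquad P_j=\partial_1+\dots+\partial_j,\qquad u_{il}=\partial_i\partial_l\log\Psi .
\]
Thus $D_j$ moves two neighbors apart, while $P_j$ increases $g_j$ and fixes the other gaps. Note that
\begin{equation}\label{eq:Dpsi}
D_j\log\psi=D_j\log\Psi-\tfrac{n\gamma}2\,\mathbf 1_{j=n-1}.
\end{equation}
The derivatives of $\log\Psi$ are polynomials in conditional moments of edge terms, and each edge term is at most $\sum_x\xi_x$. So these derivatives have all moments, which justifies the integrations by parts below.

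For two variables $\Psi$ equals $K(g_1)$, where $K(g)=2K_0(2e^{-g/2})$ and $K_0$ is the Macdonald function. For $g\ge0$ we have $K\asymp1+g$ and $0\le K'/K\le C/(1+g)$. As $g\to-\infty$, $K$ decays doubly exponentially and $0\le K'/K\le Ce^{-g/2}$. The next lemma is proved in Section \ref{sec:appendix}.

\begin{lemma}\label{lm:mono}
The following hold on all of $\R^n$.
\begin{enumerate}[(a)]
\item $u_{il}\ge0$ for $i\ne l$.
\item $D_jP_l\log\Psi\ge0$ for $j\ne l$.
\item $D_j\log\Psi(\lambda_1,\dots,\lambda_n)\le D_j\log\Psi(\lambda_a,\dots,\lambda_b)$ for $a\le j<b$.
\item $\Psi(\lambda)/K(g_j)$ is log-concave for every $j$.
\end{enumerate}
\end{lemma}

By (a), the vector $(\lambda_i-\lambda_b)_{i\ne b}$ satisfies the FKG inequality. So $\lambda_a-\lambda_b$ and $g_b=-(\lambda_{b+1}-\lambda_b)$ have nonpositive covariance. By induction,
\begin{equation}\label{eq:FKG}
\Var(g_a+\dots+g_b)\le\Var\,g_a+\dots+\Var\,g_b .
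\end{equation}

\subsection{The size of a gap}\label{sec:size}

We first establish level repulsion. Put $p_j=\E e^{-g_j}$.

\begin{lemma}\label{lm:gap}
Let $j\le n-2$.
\begin{enumerate}[(a)]
\item $\Pp(g_j<s)\le Cs^{\beta+1}p_j$ for $s\ge1$.
\item If $m_j$ exceeds a suitable constant, there is $\ell\ge1$ with $\ell\asymp m_j$ such that the density of $g_j$ is at most $C\ell^{-\beta-1}K(g)^\beta e^{-g/\ell}$. In particular,
\[
p_j\le Cm_j^{-\beta-1},\qquad\E|g_j|^3\le Cm_j^3,\qquad\E\big[(K'/K)(g_j)^{3/2}\big]\le Cm_j^{-3/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lm:mono}(c,d) and \eqref{eq:Dpsi}, the function $\psi/K(g_j)$ is log-concave and nonincreasing in the direction $D_j$. So the density of $g_j$ is $K^\beta h$, with $h$ log-concave and nonincreasing. We have $h(0)\le C\Pp(-1<g_j<0)$ and $\Pp(g_j<0)\le p_j$. This gives (a).

Define $\ell>0$ by $h(\ell)=h(0)/e$. Then $h\ge h(0)/e$ on $[0,\ell]$, and $h(g)\le h(0)e^{1-g/\ell}$ for all real $g$. If $\ell\le1$, this bound and $h(0)\le C$ give $m_j\le C$. So we may assume $\ell>1$. Normalization then gives $h(0)\asymp\ell^{-\beta-1}$. It follows that $\E g_j^+\asymp\ell$ and $\E g_j^-\le C$, which proves (b).
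\end{proof}

Next we compare the gaps with their shift by one index. Write $\tilde g_j=\lambda^-_j-\lambda^-_{j+1}$ for the gaps of the polymer of size $n-1$. We use the diffusion
\begin{equation}\label{eq:langevin}
d\lambda=d\mathcal B+\tfrac\beta2\nabla\log\psi(\lambda)\,ds,
\end{equation}
where $\mathcal B$ is a standard Brownian motion. It does not explode, because $\log\psi$ is concave. Its gaps form a nondegenerate ergodic diffusion with invariant density proportional to $\psi^\beta$. The drift of $g_j$ is $\frac\beta2D_j\log\psi$.

\begin{lemma}\label{lm:shift}
\begin{enumerate}[(a)]
\item $(g_2,\dots,g_{n-1})$ is stochastically dominated by $(\tilde g_1,\dots,\tilde g_{n-2})$.
\item $\E|\lambda_j-\lambda_j^-|\le C\log n$ for $j\le n-2$.
\item $m_j\ge-C\log n$ and $m_{j+1}\le m_j+C\log n$ for $j\le n-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Run \eqref{eq:langevin} for the sizes $n$ and $n-1$. Drive particle $i+1$ of the first system and particle $i$ of the second by the same Brownian motion. At equal values of the corresponding gaps, the drift of $g_{j+1}$ is at most that of $\tilde g_j$, by Lemma \ref{lm:mono}(c) and \eqref{eq:Dpsi}. By Lemma \ref{lm:mono}(b), the drift of $\tilde g_j$ is nondecreasing in every other gap. The comparison theorem for cooperative differential equations shows that the inequalities $g_{j+1}\le\tilde g_j$ are preserved. Now let time tend to infinity.

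(b) By \eqref{eq:move} it suffices to show that $\E|\log J_j|\le C\log n$. The upper tail is controlled by $J_j\le\sum_x\xi_x$. Given all entries of the array other than $\lambda_j$, the sum $J_j+J_j'$ has density proportional to $s^{\beta\gamma/2-1}e^{-\beta(s+a/s)/2}$, for some $a\ge0$. It therefore dominates a fixed Gamma variable. For $\beta=1$ we have $J_j=J_j'$. For $\beta=2$ the two variables are independent and identically distributed given $\lambda$. In both cases
\[
\Pp(J_j<\varepsilon)\le\Pp(J_j+J_j'<2\varepsilon)^{1/2}\le C\varepsilon^c .
\]

(c) The first bound holds because $e^{-g_j}$ is a product of two edge terms. The second follows from (a) and (b).
\end{proof}

\begin{proposition}\label{prop:mean2}
For $\beta=2$ and $1\le j\le cn$ we have $m_j\asymp(n/j)^{1/3}$.
\end{proposition}

\begin{proof}
When $p_j$ is small, Lemma \ref{lm:gap}(a) and the bound $\E g_j^-\le p_j$ give $m_j\ge cp_j^{-1/3}$. Lemma \ref{lm:gap}(b) gives the reverse inequality. So it suffices to show that $p_j\asymp j/n$.

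By \eqref{eq:toda} and translation invariance of $\Psi$,
\[
\Delta\psi/\psi=2\sum_ie^{-g_i}+n\gamma\,\partial_n\log\Psi+\text{const}.
\]
The function $\psi^2P_j(\Delta\psi/\psi)$ is the divergence of $\psi^2\nabla P_j\log\psi$, so its integral over the gaps is zero. Thus
\begin{equation}\label{eq:force}
2p_j=n\gamma\sum_{i\le j}\E u_{in}.
\end{equation}
On functions of the gaps, $P_{n-1}=-\partial_n$. Hence Lemma \ref{lm:mono}(a,b) gives
\begin{equation}\label{eq:uincr}
0\le u_{1n}\le u_{2n}\le\dots\le u_{n-1,n}.
\end{equation}
It follows that $p_j\ge jp_1$. By (F4), $\Pp(g_1<Cn^{1/3})\ge1/2$, so Lemma \ref{lm:gap}(a) gives $p_1\ge c/n$. This is the lower bound.

For the upper bound, add $s\,(n+1-(x_1+x_2)/2)$ to each $t_x$ in the integral defining $\Psi$. This moves $\lambda_i$ by $si$ and multiplies $W$ by $e^{s/2}$. Differentiate $\log\Psi$ twice in $s$ and use $\sum_lu_{il}=0$. We get
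\[
\sum_{i<l}(l-i)^2u_{il}=\tfrac14\E[W\mid\lambda]-\tfrac14\Var(W\mid\lambda).
\]
The mean of the right side is at most $\gamma n^2$. Let $r=\lfloor n/3\rfloor$. By Lemma \ref{lm:mono}(b), the sum $\sum_{i\le r}u_{il}$ is nonincreasing in $l>r$. Keeping only the terms with $i\le r$ and $l>n-r$, we obtain
\[
r\,(n/3)^2\sum_{i\le r}\E u_{in}\le\gamma n^2 .
\]
By \eqref{eq:uincr}, $\E u_{in}\le Cn^{-2}$ for $i\le n/6$. Now \eqref{eq:force} gives $p_j\le Cj/n$.
\end{proof}

Identity \eqref{eq:force} is special to $\beta=2$. We transfer the estimate to $\beta=1$ through Section \ref{sec:eigen}.

\begin{proposition}\label{prop:mean1}
In case (b) of Theorem \ref{th:whittaker}, $m_k\asymp(n/k)^{1/3}$ for large $n$.
\end{proposition}

\begin{proof}
Let $r\to\infty$ with $r^4\log^3n=o(n)$. Then $r^2\log n$ and $n^{1/3}$ are both $o(r^{2/3}n^{1/3})$. By Proposition \ref{prop:mean2} and \eqref{eq:edge}, the square polymer satisfies
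\[
r\bar fn-\E\log\tau_r(\xi)\asymp r^{5/3}n^{1/3}.
\]
The variable $\max_TZ(T,T_r)$ has the law of $\tau_r^*$. So \eqref{eq:split}, \eqref{eq:triangle2}, \eqref{eq:Theta} and (F2) give
\[
\E\log\tau_r(\xi)\le2\,\E\log\tau_r^*+Cr\log n\le\E\log\tau_r(\xi'')+Cr\log n .
\]
Put $y_i=\bar fn-\E\lambda_i(\xi'')$. The last two displays and Proposition \ref{prop:half}(b) show that
\[
\sum_{i\le r}y_i\le Cr^{5/3}n^{1/3},\qquad\sum_{i\le r}y_{2i}\ge cr^{5/3}n^{1/3}.
\]
We also have $y_1=O(n^{1/3})$ and $y_{i+1}-y_i=m_i\ge-C\log n$. Apply the first bound at $2r$ and the second at $\lfloor r/2\rfloor$. This gives $y_r\asymp r^{2/3}n^{1/3}$ for every such sequence $r$.

By Lemma \ref{lm:shift}(c), for every fixed integer $R>1$,
\[
\lfloor k/2\rfloor(m_k-Ck\log n)\le y_k-y_{\lceil k/2\rceil},\qquad
y_{Rk}-y_k\le(R-1)k\,(m_k+CRk\log n).
\]
The first inequality gives the upper bound on $m_k$. The second gives the lower bound when $R$ is a large constant.
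\end{proof}

\subsection{The limiting drift}\label{sec:drift}

Let $Y=(Y_j)_{j\in\Z}$ be a sequence of positive numbers. Choose points $z_j$ with $z_j-z_{j+1}=Y_j$. For a finite interval $I$ containing $j$ and $j+1$, put
\begin{align*}
b_j^I(Y)&=\sum_{l\in I\setminus\{j\}}\frac1{z_j-z_l}-\sum_{l\in I\setminus\{j+1\}}\frac1{z_{j+1}-z_l}\\
&=\frac2{Y_j}-\sum_{l\in I\setminus\{j,j+1\}}\frac{Y_j}{(z_j-z_l)(z_{j+1}-z_l)}.
\end{align*}
As $I$ increases to $\Z$, this decreases to a limit $b_j(Y)\in[-\infty,2/Y_j]$. It is the force on the $j$th gap in a logarithmic gas.

\begin{lemma}\label{lm:stationary}
Let $Y$ be a random positive sequence with $\E Y_0=1$. Suppose that, for all $j$ and $r$,
\begin{enumerate}[(i)]
\item $\E Y_j^3+\E Y_j^{-3/2}\le C$;
\item $\Var(Y_{j+1}+\dots+Y_{j+r})\le Cr$;
\item the shifted sequence $(Y_{i+1})_{i\in\Z}$ is stochastically dominated by $Y$;
\item $\E b_j(Y)\ge0$.
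\end{enumerate}
Then $Y$ is stationary and $\E b_j(Y)=0$.
\end{lemma}

\begin{proof}
By (i) and (iii), the means $\E Y_j$ are nonincreasing and have limits $\mu_\pm\in(0,\infty)$ as $j\to\pm\infty$. Put $z(s)=-\mu_-s$ for $s\le0$ and $z(s)=-\mu_+s$ for $s\ge0$.

Fix a smooth nonzero function $\theta\ge0$ supported in $(-2,-1)$, and an integer $R>2$. Let $I=[-RN,RN]$ and $\varphi_i=\theta(i/N)-\theta((i-1)/N)$. By (iv) and summation by parts,
\begin{equation}\label{eq:test}
0\le\sum_j\theta(j/N)\,\E b_j\le\sum_j\theta(j/N)\,\E b_j^I=\sum_{i<l\text{ in }I}\E\,\frac{\varphi_i-\varphi_l}{z_i-z_l}.
\end{equation}
Here $|\varphi_i-\varphi_l|=O((l-i)/N^2)$. The variable $(l-i)/(z_i-z_l)$ is at most the average of $1/Y_i,\dots,1/Y_{l-1}$, so it is bounded in $L^{3/2}$. By (ii), $(z_{\lfloor sN\rfloor}-z_{\lfloor tN\rfloor})/N\to z(s)-z(t)$ in probability. So, as $N\to\infty$, the right side of \eqref{eq:test} tends to $\int\theta'(s)H_R(s)\,ds$, where for $s<0$
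\[
H_R(s)=\mathrm{p.v.}\!\int_{-R}^R\frac{dt}{z(s)-z(t)}
=\frac1{\mu_-}\log\frac{|s|}{R-|s|}+\frac1{\mu_+}\log\frac{\mu_-|s|+\mu_+R}{\mu_-|s|}.
\]
As $R\to\infty$, this integral tends to
\[
\Big(\frac1{\mu_+}-\frac1{\mu_-}\Big)\int\frac{\theta(s)}s\,ds,
\]
which is negative if $\mu_+<\mu_-$. Hence all the means equal $1$. Stochastically ordered sequences with equal means have the same law, so $Y$ is stationary.

The first sum in \eqref{eq:test} is now $(1+o(1))\,N\,\E b_0\int\theta$, while the right side is bounded in $N$. So $\E b_0=0$.
\end{proof}

Now take either case of Theorem \ref{th:whittaker}, and put
\[
Y_j^{(n)}=g_{k+j}/m_k,\qquad B_j^{(n)}=m_k\,D_{k+j}\log\psi .
\]
By Propositions \ref{prop:mean2} and \ref{prop:mean1}, $m_{k+j}\asymp m_k$ for each fixed $j$ and large $n$, and $m_k/\log n\to\infty$. By Lemma \ref{lm:gap}(b), the sequence $Y^{(n)}$ is tight. Pass to a subsequence and a probability space on which $Y^{(n)}\to Y$ almost surely.

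\begin{proposition}\label{prop:drift}
The limit $Y$ is stationary and satisfies the hypotheses of Lemma \ref{lm:stationary}. Moreover, $B_j^{(n)}\to b_j(Y)$ in $L^1$ for every $j$.
\end{proposition}

\begin{proof}
Lemma \ref{lm:gap}(b) shows that $Y_j>0$, with density at most $Cy^\beta e^{-cy}$, and that $\E Y_0=1$. This gives (i). Property (ii) follows from \eqref{eq:FKG}. Property (iii) follows from Lemma \ref{lm:shift}(a,b), since $\log n=o(m_k)$.

Pointwise convergence of concave functions to a smooth limit implies locally uniform convergence of their gradients. We apply this to the logarithm of the limit in \eqref{eq:toda}, for the particles with indices in $k+I$. Together with Lemma \ref{lm:mono}(c), it gives $\limsup B_j^{(n)}\le b_j^I(Y)$ for every $I$. Therefore
\[
\limsup_nB_j^{(n)}\le b_j(Y)\quad\text{almost surely}.
\]
Lemma \ref{lm:mono}(c) also gives $B_j^{(n)}\le2m_k(K'/K)(g_{k+j})$. The right side is bounded in $L^{3/2}$ by Lemma \ref{lm:gap}(b). Integration by parts gives $\E B_j^{(n)}=0$. Fatou's lemma now yields (iv), and in particular $b_j(Y)$ is integrable.

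By Lemma \ref{lm:stationary}, $Y$ is stationary and $B_j^{(n)}-b_j(Y)$ has mean zero. Its positive part is uniformly integrable and tends to zero almost surely. So it tends to zero in $L^1$.
\end{proof}

The same conclusion holds for the circular $\beta$-ensemble. Its density is proportional to $\Pi^\beta$, where $\Pi=\prod_{i<l}|\sin(\pi(z_i-z_l)/n)|$. Label the points cyclically, and let $Y'^{(n)}$ be the gaps. Then $B_j'^{(n)}=D_j\log\Pi$ equals
\[
\frac{2\pi}n\cot\frac{\pi Y_j'^{(n)}}n+\frac\pi n\sum_{l\ne j,j+1}\Big(\cot\frac{\pi(z_j-z_l)}n-\cot\frac{\pi(z_{j+1}-z_l)}n\Big).
\]
Every term of the sum is negative. So if $Y'^{(n)}\to\zeta^\beta$ almost surely, then $\limsup B_j'^{(n)}\le b_j(\zeta^\beta)$. Also $B_j'^{(n)}\le2/Y_j'^{(n)}$, and $\E B_j'^{(n)}=0$ by cyclic symmetry. The classical correlation functions \cite{Forrester} show that the gap density is $O(y^\beta)$ at zero, uniformly in $n$, and that $\zeta^\beta$ satisfies (i). The FKG argument for \eqref{eq:FKG} gives (ii), and (iii) holds by stationarity. The proof of Proposition \ref{prop:drift} therefore gives
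\begin{equation}\label{eq:circ}
B_j'^{(n)}\to b_j(\zeta^\beta)\quad\text{in }L^1 .
\end{equation}

\subsection{Level spacings in the three domains}\label{sec:spacings}

\begin{proof}[Proof of Theorem \ref{th:whittaker}]
It remains to show that the subsequential limit $Y$ has the law of $\zeta^\beta$.

\emph{Step 1: a coupling.} Run \eqref{eq:langevin} in equilibrium, with space scaled by $m_k$ and time by $m_k^2$. The drift of $Y_j^{(n)}$ is then $\frac\beta2B_j^{(n)}$. Also run Dyson's circular Brownian motion $dz=d\mathcal B+\frac\beta2\nabla\log\Pi\,ds$ in equilibrium. It has no collisions for $\beta\ge1$ \cite{CL}. For $|j|<k/2$, drive particle $k+j$ of the first process and particle $j$ of the second by the same Brownian motion.

For fixed $j$, the noise cancels in $\delta_j^{(n)}=Y_j^{(n)}-Y_j'^{(n)}$. Let $F$ be continuous with $|F|\le1$. Differentiating a primitive of $F$ along $\delta_j^{(n)}$ gives
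\[
\Big|\frac1n\int_0^n\E\Big[F(\delta_j^{(n)})\big(B_j^{(n)}-B_j'^{(n)}\big)\Big]ds\Big|\le\frac Cn .
\]
Take a subsequential limit of the joint law of the two gap sequences at a uniform time in $[0,n]$. It is a coupling $(Y,Y')$ in which $Y'$ has the law of $\zeta^\beta$. By Proposition \ref{prop:drift} and \eqref{eq:circ}, each drift and its limit are approximated in $L^1$ by the same bounded continuous functions of finitely many gaps. The approximation errors depend only on the marginal laws. Hence, with $\delta=Y-Y'$,
\begin{equation}\label{eq:coupling}
\E\big[F(\delta_j)\,(b_j(Y)-b_j(Y'))\big]=0\qquad\text{for all }j\text{ and }F.
\end{equation}
For the same reason, the set of couplings satisfying \eqref{eq:coupling} is weakly closed. It is also convex and invariant under shifts. By averaging over shifts we may assume that $(Y,Y')$ is jointly stationary. By dominated convergence, \eqref{eq:coupling} extends to $F=\sgn$, with $\sgn\,0=0$.

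\emph{Step 2: the coupled sequences agree.} For a finite interval $I$, put $Y_I=\sum_{i\in I}Y_i$ and $q_I=1/(Y_IY_I')$. We have
\[
b_j(Y)=\frac2{Y_j}+\sum_{i>j}\Big(\frac1{Y_{[j,i]}}-\frac1{Y_{[j+1,i]}}\Big)+\sum_{i<j}\Big(\frac1{Y_{[i,j]}}-\frac1{Y_{[i,j-1]}}\Big)
\]
and $1/Y_I-1/Y_I'=-q_I\sum_{l\in I}\delta_l$. Collecting terms gives $b_j(Y)-b_j(Y')=\sum_lN_{jl}\delta_l$, where
\[
N_{jl}=\begin{cases}
\sum_{i\ge l}\big(q_{[j+1,i]}-q_{[j,i]}\big),&l>j,\\[2pt]
\sum_{i\le l}\big(q_{[i,j-1]}-q_{[i,j]}\big),&l<j,\\[2pt]
-\sum_{i\ge j}q_{[j,i]}-\sum_{i\le j}q_{[i,j]},&l=j.
\end{cases}
\]
The off-diagonal entries are strictly positive, and $\sum_jN_{jl}=0$ by telescoping.

These rearrangements are justified by absolute convergence. Indeed, (i) gives $\|1/Y_I\|_{3/2}\le C/|I|$, and likewise for $Y'$. If $0\in I$, then $Y_0/Y_I\le1$, and H\"older's inequality gives
\[
\E[Y_0q_I]\le\big(\E[Y_0/Y_I]\big)^{1/3}\,\|1/Y_I'\|_{3/2}\le C|I|^{-4/3}.
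\]
The same holds for $\E[Y_0'q_I]$. So by stationarity
\[
\sum_l\E|N_{0l}\delta_l|=\sum_j\E|N_{j0}\delta_0|=2\,\E|N_{00}\delta_0|<\infty .
\]

Using stationarity again, \eqref{eq:coupling} with $F=\sgn$ becomes
\[
0=\sum_j\E\big[\sgn(\delta_j)N_{j0}\delta_0\big]=\sum_{j\ne0}\E\big[N_{j0}\big(\sgn(\delta_j)\,\delta_0-|\delta_0|\big)\big].
\]
Each integrand on the right is nonpositive, so it vanishes almost surely. Thus the $\delta_j$ are all positive, all negative or all zero. By (ii), the averages of $Y$ and of $Y'$ both tend to $1$. By the ergodic theorem, $\delta_0$ has conditional mean zero given the invariant $\sigma$-field. This excludes the first two cases, so $Y=Y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The hypothesis gives $k\log n=o((n/k)^{1/3})$. By \eqref{eq:Theta}, errors of order $k\log\Theta$, $k\log\Theta'$ and $k\log\Theta''$ are therefore negligible in probability.

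For the rhombus, \eqref{eq:rhombus} lets us replace $-\log E_{k+j}$ by $\lambda_{k+j}$. Apply Theorem \ref{th:whittaker}(a) with $m=m_k$.

For the triangle, \eqref{eq:triangle2} lets us replace $-\log E_{k+j}$ by $\frac12\lambda_{k+j}(\xi')$. Apply (F2) and Theorem \ref{th:whittaker}(b) with $m=m_k/2$.

For the half rhombus, apply Theorem \ref{th:whittaker}(b) at the index $2k$. The limiting gaps are positive, so the hypothesis of Proposition \ref{prop:half}(a) holds at $k+j$ with probability tending to one. We may thus replace $-\log E_{k+j}$ by $\lambda_{2k+2j}(\xi'')$. With $m=2m_{2k}$, the spacings converge to $\big((\zeta^1_{2j}+\zeta^1_{2j+1})/2\big)_{j\in\Z}$. By the theorem of Mehta and Dyson \cite{MD}, alternate points of the circular ensemble with $\beta=1$ and $2n$ points form the circular ensemble with $\beta=4$ and $n$ points. So the limit is $\zeta^4$.
\end{proof}

\section{Appendix: rerouting and monotonicity}\label{sec:appendix}

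We prove the two deferred lemmas. The idea of the first is to walk the extra source back to the corner along a straight line. Whenever another path is in the way, the two paths exchange their continuations.

\begin{proof}[Proof of Lemma \ref{lm:reroute}]
Take a system from $S_{k-1}+x$ to $T_{k-1}+y$, and call the source $x$ \emph{active}. A \emph{left step} from an active source $a$ examines the site $z=a-e_1$ and does the following.
\begin{enumerate}
\item If $z$ is vacant, add it with the edge $z\to a$. The new active source is $z$.
\item If $z$ is a sink, add the edge $z\to a$ and stop the whole procedure. We call this a \emph{merger}.
\item Otherwise $z$ is followed on its path by $z+e_2$. Replace that edge by $z\to a$. The new active source is $z+e_2$. We call this a \emph{switch}.
\end{enumerate}
A \emph{down step} is the same with $e_1$ and $e_2$ interchanged. Neither kind of step raises the level of the active source or vacates a site.

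In the first phase we make left steps until the active source is in the first column. In the second phase we make down steps until it is in the first row. We then treat the sink $y$ by the two phases obtained from these by a half turn of $Q$.

Each phase has at most $k-1$ switches. Consider the first phase, and the paths as they are at its start. The examined sites lie strictly to the left of the path from $x$. After a switch at $z$, all sites examined later lie strictly above and strictly to the left of $z$, so they are not on the path through $z$. The switches thus meet distinct paths among the other $k-1$. The other phases are symmetric.

It follows that the second phase stays in the first $k$ columns and ends at level at most $k$. The first two phases never examine the last column, so they can merge only with $y$. Likewise, the last two phases can merge only with the extra source. A merger therefore leaves a system from $S_{k-1}$ to $T_{k-1}$. If $x=y$ there is no merger, because the first two phases examine only levels below $|x|$ and the last two only levels above it.

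Without a merger, we end with $k$ paths whose sources have level at most $k$ and whose sinks have level at least $2n-k$. The paths from $S_{k-1}$ fill all levels below $k$, and the $k$ paths fill $L_k$. The same is true at the other corner. So the occupied set is that of a system from $S_k$ to $T_k$.

The added sites form at most $k$ straight runs in each phase, separated by switches. Record the $4k$ run lengths, padding with zeros. There are at most $n^{4k}$ records, and a record determines the added sites. The original weight is the final weight times the product of $\xi$ over the added sites. This product is at most $(\Theta/n)^{4k}$.

Finally, a system is determined by its sources, its sinks and its occupied set, since edges between consecutive levels preserve order. So the record and the final occupied set determine the original system. Summing over records proves the first inequality.

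For the second inequality, stop the third phase when the sink reaches $L_n$, and omit the fourth. The first two phases examine only levels below $n$, so they never meet $T$. The final set of sinks lies in $L_n$ and is determined by the record. The rest of the argument is unchanged.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:mono}]
All four statements can be written as inequalities between finite differences. So they pass to pointwise limits, and by (F3) it suffices to prove them for $\Phi_\nu$.

\emph{Parts (a) and (b).} Approximate $e^{-g}$ from below by smooth convex functions $v\ge0$ whose derivatives of every positive order are bounded. Let $V=\sum_jv(g_j)$ and
\[
w(s,\lambda)=\log\E\exp\Big(-\int_0^sV(\lambda(r))\,dr\Big).
\]
It suffices to treat $w$. Its spatial derivatives are bounded on bounded time intervals, and
\[
\partial_sw=\tfrac12\Delta w+\nu\cdot\nabla w+\tfrac12|\nabla w|^2-V,\qquad w(0,\cdot)=0 .
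\]
Let $U$ be either the matrix $(\partial_j\partial_lw)$ or the matrix $(D_jP_lw)$. Functions $f,f'$ of the gaps satisfy $\nabla f\cdot\nabla f'=\sum_i(P_if)(D_if')$. So in both cases differentiating the equation gives
\[
(\partial_s-\mathcal L)U=U^2+\mathcal S,\qquad\mathcal L=\tfrac12\Delta+(\nu+\nabla w)\cdot\nabla .
\]
Here $\mathcal S_{jl}=-\partial_j\partial_lV$ in the first case, and $\mathcal S_{jl}=-v''(g_l)D_jg_l$ in the second. Since $v$ is convex, $\mathcal S_{jl}\ge0$ for $j\ne l$.

Let $\eta(s)$ be the supremum, over $\lambda$ and $j\ne l$, of the negative part of $U_{jl}(s,\lambda)$. On a bounded time interval there is a constant $C'$ such that, for $j\ne l$,
\[
(\partial_s-\mathcal L-U_{jj}-U_{ll})U_{jl}\ge\sum_{i\ne j,l}U_{ji}U_{il}\ge-C'\eta(s).
\]
The coefficients are bounded and $U(0,\cdot)=0$. The Feynman--Kac formula gives $\eta(s)\le C''\int_0^s\eta$, so $\eta=0$. This proves (a) and (b).

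\emph{Part (c).} By (b), the increments of $w$ in the direction $D_j$ can only grow when $g_{a-1}$ and $g_b$ are increased. Send these gaps, if present, to $+\infty$. The expectation defining $w$ then factorizes over the blocks of particles, and only the block $a,\dots,b$ contributes to the increments. This proves (c).

\emph{Part (d).} Let $\kappa=\nu_j-\nu_{j+1}$, and let $\phi(g)$ be the function \eqref{eq:FK} for the two particles $j,j+1$. It is log-concave, solves $\phi''+\kappa\phi'=e^{-g}\phi$, and is proportional to $e^{-\kappa g/2}K_\kappa(2e^{-g/2})$. We must show that $\Phi_\nu/\phi(g_j)$ is log-concave.

We first check that $\rho=\phi'/\phi$ is convex. Differentiate $\rho'+\rho^2+\kappa\rho=e^{-g}$ three times. The function $y=\rho''$ then satisfies
\[
y''+(2\rho+\kappa)y'+6\rho'y=-e^{-g}.
\]
Since $\rho'\le0$, the left side would be nonnegative at a negative local minimum of $y$. So there is no such minimum. The asymptotics of $K_\kappa$ give $y\to\infty$ as $g\to-\infty$ and $y\to0$ as $g\to\infty$. Hence $y\ge0$.

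Now change measure by the bounded martingale
\[
\phi(g_j(s))\exp\Big(-\int_0^se^{-g_j(r)}dr\Big)\Big/\phi(g_j).
\]
Then $\Phi_\nu/\phi(g_j)$ is the expectation, under the new measure, of
\begin{equation}\label{eq:doob}
\exp\Big(-\int_0^\infty\sum_{l\ne j}e^{-g_l(s)}ds\Big).
\end{equation}
By Girsanov's theorem, the gaps can be written as
\[
g_l(s)=g_l+X_l(s)+(D_jg_l)\,\mathcal I(s),\qquad
\mathcal I'(s)=\rho\big(g_j+X_j(s)+2\mathcal I(s)\big),\quad\mathcal I(0)=0 .
\]
Here $X$ is a Gaussian process whose law does not depend on $\lambda$.

The function $\mathcal I(s)$ is convex in the pair $(g_j,X)$. Indeed, since $\rho$ is convex, the average of the solutions for two such pairs is a supersolution for the averaged pair. For $l\ne j$ we have $D_jg_l\in\{0,-1\}$, so $e^{-g_l(s)}$ is convex in $(\lambda,X)$. Thus \eqref{eq:doob} is log-concave in $(\lambda,X)$. Pr\'ekopa's theorem for the Gaussian law of $X$ shows that its expectation is log-concave in $\lambda$.
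\end{proof}

\end{document}
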